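\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\p}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\one}{\mathbf 1}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\eps}{\varepsilon}

\title{The minimax risk of multi-reference alignment\\ at every bandwidth, noise level and sample size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to universal constants, the minimax risk of continuous multi-reference alignment over all signals of bandwidth $s$ and norm at most one. The result holds for every $s\ge2$, every noise level $\sigma$ and every sample size $n$, with no assumption on the Fourier coefficients. It answers the questions of Bandeira, Rigollet and Weed on small coefficients and on the dimension, and it shows that the remainder term in their upper bound is absent from the minimax risk. For $\sigma\ge1$, a fixed small error requires and is achieved with $(\sigma^2\log s)^{\Theta(\log s)}$ samples, while the exponent $2s-1$ governs only errors below $1/s$. The upper bounds rest on a transference theorem for twisted partition functions, proved with correlation inequalities for the plane rotator model.
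\end{abstract}

\section{Introduction}

Multi-reference alignment is the problem of recovering a periodic signal from noisy copies that have undergone unknown shifts. It is the simplest of a family of models, motivated by cryo-electron microscopy, in which a latent group element acts on each observation. Its statistical difficulty depends strongly on the signal, and the worst case is understood only in fixed dimension and under a separation condition. Our goal is to remove both restrictions.

\subsection{The phase shift model}

Fix $s\ge2$ and identify $\C^s$ with $\R^{2s}$. The circle $\T=\R/2\pi\Z$ acts by $(G_t\theta)_k=e^{ikt}\theta_k$ for $k\in[s]=\{1,\dots,s\}$. We observe $n$ independent copies $Y_1,\dots,Y_n$ of
\begin{equation}\label{eq:model}
Y=G_t\theta+\sigma\xi,
\end{equation}
where $t$ is uniform on $\T$, $\xi\sim\mathcal N(0,I_{2s})$ is independent of $t$, and $\sigma>0$ is known. The law of $Y$ is denoted by $P_\theta$. The loss and the minimax risk are
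\[
\rho(\phi,\theta)=\min_t\|G_t\phi-\theta\|,\qquad
R_n=\inf_{\tilde\theta}\sup_{\|\theta\|\le1}\E_\theta\,\rho(\tilde\theta,\theta).
\]

This is the phase shift model of \cite{BRW} for signals in $\R^L$ with Fourier support in $[-s,s]$; our $\theta_k$ is $\sqrt2$ times the $k$th Fourier coefficient. Frequencies above $s$ contain only noise, so $L\ge2s+1$ plays no role. The zero frequency is estimated by a sample mean with error $\sigma/\sqrt n$, and we omit it. Since it can carry the whole norm of the signal, the normalization in \cite{BRW} amounts to an upper bound on $\|\theta\|$.

\subsection{Prior work}

Bandeira, Rigollet and Weed \cite{BRW} assume that $\sigma\gtrsim1$ and that every nonzero Fourier coefficient has modulus at least a constant $c_0$. They prove a lower bound of order $1\wedge\sigma^{2s-1}/\sqrt n$ and an upper bound of order
\[
\frac{\sigma^{2s-1}}{\sqrt n}+\sigma^{12s-11}\frac{\log n}n ,
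\]
with constants depending on $L$ and $c_0$. They ask for the rate without the assumption on the coefficients and for the dependence on the dimension, and they conjecture that the second term is an artifact of their analysis.

Later work has mostly concerned easier signals. For signals with full Fourier support the sample complexity is of order $\sigma^6$ \cite{PWBRS}. Dou, Fan and Zhou \cite{DFZ} obtain rates that are explicit in the bandwidth when all coefficients are comparable to $k^{-\beta}$, $\beta<1/2$. High-dimensional random signals are treated in \cite{RBO} and sparse signals in \cite{GMP}. For general models in fixed dimension, the sample complexity at high noise is governed by the number of moments needed for identification \cite{BBKNPW,BBE}. None of these results gives the worst-case risk as a function of the bandwidth.

Two features of our answer have counterparts for finite Gaussian mixtures: exponents of the form $1/(4s-2)$ \cite{HK,WY}, and well-separated mixtures that share logarithmically many moments \cite{RV}.

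\subsection{The partition function approach}

Suppose that $\phi_k=e^{i\alpha_k}\theta_k$. The moments of $P_\theta$ and $P_\phi$ agree up to order $q$ when $a\cdot\alpha=0$ in $\T$ for every integer relation $\sum_kka_k=0$ of length $\|a\|_1\le q$ among the active frequencies. The orbits are close when $\alpha$ is close to a character $k\mapsto kt$. We must therefore pass from short relations to a covering radius, as in the transference theorems for lattices \cite{Ban}. Here the statement has to tolerate errors and coefficients of very different sizes.

We encode all relations at once in a partition function, and we control its effective dimension with the inequalities of Ginibre \cite{Gin} and of Messager, Miracle-Sol\'e and Pfister \cite{MMP}. Related inequalities for Gaussians on lattices appear in \cite{RS}.

\subsection{Organization of the paper}

Section~\ref{sec:main} states the results, and Section~\ref{sec:transfer} proves the transference theorem. The upper bounds are proved in Section~\ref{sec:upper} and the lower bounds in Section~\ref{sec:lower}. Appendix~\ref{app:info} compares partition functions with statistical distances, and Appendix~\ref{app:lemmas} contains the remaining lemmas.

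\subsection{Notation}

The letters $c,C$ denote positive universal constants that may change from line to line, and $\asymp$ hides only such constants. The measure $dt$ on $\T$ has mass one, and $|x|_\T$ is the distance from $x$ to $2\pi\Z$. For $\nu\in[0,\infty)^s$ we write $|\nu|=\sum_k\nu_k$; inequalities and powers of vectors are taken coordinatewise.

The modified Bessel functions are denoted by $I_j$. They satisfy $e^{-x}I_0(x)\asymp(1+x)^{-1/2}$. The relations $I_{j-1}=I_{j+1}+(2j/x)I_j$ and $I_{j+1}\le I_j$ give
\begin{equation}\label{eq:bessel}
\frac{I_j(x)}{I_0(x)}\ge\Big(\frac x{2j+x}\Big)^j .
\end{equation}
We also use the Poisson tail bound $\p[\mathrm{Poi}(v)>K]\le(ev/K)^K$.

\section{Main results}\label{sec:main}

Define
\[
\ell=\log(ns),\qquad m=\frac{\ell}{\log(e+\sigma^2\ell)},\qquad d=\frac{\log s}{\log(e+m/\log s)},\qquad \eta=\sigma\sqrt s\;n^{-\frac1{4s-2}} .
\]
One may think of $m$ as the number of moments that the sample can estimate, and of $d$ as the largest number of frequencies in $[s]$ with no relation of length $m$. The rate is
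\[
\psi_n=\begin{cases}
\min\Big\{1,\ \sigma\sqrt{\dfrac sn}+\big(1\wedge\sigma\sqrt\ell\big)\dfrac dm\Big\}&\text{if }m\le s,\\[10pt]
\dfrac{1\wedge\eta}s&\text{if }m>s.
\end{cases}
\]

\begin{theorem}\label{thm:lower}
For all $s\ge2$, $n\ge1$ and $\sigma>0$, we have $R_n\ge c\,\psi_n$.
\end{theorem}

\begin{theorem}\label{thm:upper}
For all $s\ge2$, $n\ge1$ and $\sigma>0$, we have $R_n\le C\psi_n$.
\end{theorem}

The next result describes what is gained by bounding the coefficients from below. Let $\Theta(\kappa,\tau)$ consist of $0$ and of all $\theta$ such that $\|\theta\|\le1$, $\max_k|\theta_k|\ge\kappa$, and every nonzero $\theta_k$ has modulus at least $\tau$. Let $R_n(\kappa,\tau)$ be the minimax risk over this class. With the convention $1/0=\infty$, put
\[
\zeta(x)=\min\Big\{x,\ \Big(\frac{x^{2s-1}}{\kappa^{s-1}}\Big)^{1/s},\ \frac{x^{2s-1}}{(\kappa\tau)^{s-1}}\Big\}.
\]
For $\tau\le\kappa$, this is the solution $z$ of $z(z\vee\tau)^{s-1}(z\vee\kappa)^{s-1}=x^{2s-1}$.

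\begin{theorem}\label{thm:classes}
Let $0\le\tau\le\kappa\le\sigma\wedge\frac12$. Then
\[
\frac cs\big(1\wedge\zeta(c\eta)\big)\le R_n(\kappa,\tau)\le\frac Cs\big(1\wedge\zeta(C\eta)\big).
\]
The lower bound holds for all $n$, and the upper bound holds whenever $m\ge s$.
\end{theorem}

We record some consequences and limitations.

First, fix $s$, let $\sigma\ge1$, and write $\eps=\sigma^{2s-1}/\sqrt n$. If $m<s$, then $\eta\ge c$ by \eqref{eq:eta} below. Hence for \emph{all} $n$, up to constants depending only on $s$,
\[
R_n(\kappa,\tau)\quad\text{is of order}\quad\min\Big\{1,\ \eps^{\frac1{2s-1}},\ \Big(\frac\eps{\kappa^{s-1}}\Big)^{1/s},\ \frac\eps{(\kappa\tau)^{s-1}}\Big\}.
\]
The class of \cite{BRW} corresponds to $\kappa=\tau\asymp c_0$, and its risk is of order $1\wedge\eps$ with no remainder. Without $c_0$ the rate is $1\wedge\eps^{1/(2s-1)}$. It improves to $1\wedge\eps^{1/s}$ if the nonconstant part of the signal has norm of order one.

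Second, let $\sigma\ge1$ and $C/s\le\delta\le c$. Inverting $\psi_n$ shows that the least $n$ with $R_n\le\delta$ satisfies
\[
\log n\asymp\frac{\log s}{\delta\log(1/\delta)}\,\log\frac{\sigma\log s}\delta .
\]
At fixed accuracy and noise level, the worst-case sample complexity is thus $s^{\Theta(\log\log s)}$.

Third, for $n=\lceil\sigma^{4s-2}\rceil$ and large $\sigma$ we have $m>s$ and $R_n\asymp1/s$. The constant in the lower bound of \cite{BRW}, which is stated there as universal, must therefore depend on $s$.

Finally, our estimators depend on the parameters of the problem and are not computationally efficient. We make no claim about the modified maximum likelihood estimator of \cite{BRW}. In Theorem~\ref{thm:classes} the constants inside $\zeta$ leave a factor $C^s$ between the bounds in the parametric range. No such factor appears in Theorems~\ref{thm:lower} and~\ref{thm:upper}.

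\section{A transference theorem}\label{sec:transfer}

\subsection{Twisted partition functions}

For $\nu\in[0,\infty)^s$ and $\alpha\in\T^s$, define
\[
X_{\nu,\alpha}(t)=\sum_k\nu_k\big(1-\cos(kt+\alpha_k)\big),\qquad Z(\nu,\alpha)=\int e^{-X_{\nu,\alpha}(t)}dt,\qquad Z(\nu)=Z(\nu,0).
\]
If $r_k=|\theta_k|$ and $\phi_k=e^{i\alpha_k}\theta_k$, then $X_{r^2,\alpha}(t)=\frac12\|G_t\phi-\theta\|^2$. Suppressing $\alpha$ from the notation, set
\[
\Phi(\nu)=Z(\nu)-Z(\nu,\alpha),\qquad\Delta(\nu)=\Phi(\nu)/Z(\nu).
\]

Let $\Lambda=\{a\in\Z^s:\sum_kka_k=0\}$ be the lattice of relations. Let $A\in\Z^s$ have independent coordinates, with $A_k$ the difference of two independent $\mathrm{Poi}(\nu_k/2)$ variables. Equivalently, $A$ is the sum of $\mathrm{Poi}(|\nu|)$ independent signed unit steps. Since $\E e^{ixA_k}=e^{-\nu_k(1-\cos x)}$,
\begin{equation}\label{eq:poisson}
Z(\nu)=\p[A\in\Lambda],\qquad\Phi(\nu)=\E\big[\one_{A\in\Lambda}\,(1-\cos(A\cdot\alpha))\big]\ge0 .
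\end{equation}
Thus $\Delta(\nu)$ measures how badly $\alpha$ violates a random relation.

\begin{theorem}\label{thm:transfer}
There is a universal constant $C_0$ with the following property. Let $q\ge C_0\log s$, $h=\log(sq)$ and $d_q=h/\log(q/h)$. If $\Delta(\nu)\le e^{-q}$, then
\[
\min_tX_{\nu,\alpha}(t)\le C\,d_q^2/q .
\]
\end{theorem}

There is no condition on the size of $\nu$. The proof uses the following inequalities. Part (i) is due to \cite{Gin,MMP}, and we recall its short proof.

\begin{lemma}\label{lem:ginibre}
Let $(k_l)$ be a finite family of integers, with repetitions allowed. For couplings $J\ge0$ and phases $\vartheta$, let $\langle\cdot\rangle_{J,\vartheta}$ denote expectation under the density proportional to $\exp\sum_lJ_l\cos(k_lt+\vartheta_l)$. Let $\Xi(J,\vartheta)$ be its normalizing constant divided by the one for $\vartheta=0$.
\begin{itemize}
\item[(i)] If $0\le J'\le J$, then $|\langle e^{ikt}\rangle_{J',\vartheta}|\le\langle\cos kt\rangle_{J,0}$ for all $k\in\Z$.
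\item[(ii)] For all $J,J'\ge0$, we have $\Xi(J+J',\vartheta)\le\Xi(J,\vartheta)\,\Xi(J',\vartheta)$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i) it suffices to show that, for every $\vartheta_0$,
\[
\iint\big(\cos kt-\cos(kt'+\vartheta_0)\big)\exp\sum_l\big(J_l\cos k_lt+J_l'\cos(k_lt'+\vartheta_l)\big)\,dt\,dt'\ge0 .
\]
The substitution $(t,t')=(u-v,u+v)$ preserves Haar measure. It turns each function $\cos k_lt\pm\cos(k_lt'+\vartheta_l)$ into $2g(u)g(v)$ with $g$ real, and likewise the first factor. The exponent is a combination of these functions with coefficients $(J_l\pm J_l')/2\ge0$. Expanding the exponential gives a sum of squares.

For (ii), the normalizing constant for $J+J'$, divided by the product of those for $J$ and $J'$, is the integral of the product of the two densities. By Parseval's identity and (i), this integral is largest at $\vartheta=0$.
\end{proof}

Write $\langle\cdot\rangle_\nu$ for expectation under $e^{-X_{\nu,0}}/Z(\nu)$, and put
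\[
F(\nu)=-\log Z(\nu),\qquad\cE_k(\nu)=\partial_kF(\nu)=\langle1-\cos kt\rangle_\nu .
\]
By Lemma~\ref{lem:ginibre}(i), $\cE_k(\nu)$ is nonincreasing in $\nu$. The same inequality gives $\partial_k\log(Z(\nu,\alpha)/Z(\nu))\le0$, so $\Delta(\nu)$ is nondecreasing in $\nu$.

The bound $X_{\nu,0}(t)\le|\nu|s^2t^2/2$ and Jensen's inequality $Z(\nu)\le e^{-|\nu|}I_0(|\nu|)$ give
\begin{equation}\label{eq:Z}
c/s\le Z(\nu)\sqrt{1+|\nu|}\le C .
\end{equation}

The next lemma controls the effect of increasing some of the weights.

\begin{lemma}\label{lem:amplify}
For $\nu,\nu'\ge0$, $M\ge1$ and $K>0$,
\[
\Phi(\nu+M\nu')\le M^K\,\Phi(\nu+\nu')+2Z(\nu)\big(eM|\nu'|/K\big)^K .
\]
\end{lemma}

\begin{proof}
In \eqref{eq:poisson}, condition on the number $j$ of steps contributed by $M\nu'$. The conditional expectation does not depend on $M$. It lies in $[0,2Z(\nu)]$, because under the weights $\nu$ the variable $\sum_kkA_k$ has a nonnegative characteristic function and so has its largest atom at $0$. For $j\le K$, the probability of $j$ under $\mathrm{Poi}(M|\nu'|)$ is at most $M^K$ times its probability under $\mathrm{Poi}(|\nu'|)$. For $j>K$, use the Poisson tail bound.
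\end{proof}

\subsection{The effective dimension}

Define
\[
D(\nu)=\sum_k\nu_k\,\cE_k(\nu)=\frac{d}{d\log x}F(x\nu)\Big|_{x=1}.
\]
This function is subadditive, since each $\cE_k$ is nonincreasing. The next two lemmas show that, once a small part of $\nu$ is discarded, $D(x\nu)$ is essentially nonincreasing in $x\ge1$.

\begin{lemma}\label{lem:core}
For every $\nu$ there is $S\subset[s]$ such that $\cE_k(\nu\one_S)\le1/4$ for all $k\in S$ and $|\nu\one_{S^c}|\le C\log s$.
\end{lemma}

\begin{proof}
Start with $S=[s]$ and remove, one at a time, any $k\in S$ with $\cE_k(\nu\one_S)>1/4$. By monotonicity of $\cE_k$, each removal lowers $F(\nu\one_S)$ by at least $\nu_k/4$. At the end, $v=|\nu\one_{S^c}|$ satisfies
\[
v/4\le F(\nu)-F(\nu\one_S)\le\log(Cs)+\tfrac12\log(1+v)
\]
by \eqref{eq:Z}.
\end{proof}

\begin{lemma}\label{lem:decay}
If $\cE_k(\nu)\le1/4$, then $\cE_k(N\nu)\le C\cE_k(\nu)/N$ for all $N\ge1$.
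\end{lemma}

\begin{proof}
By monotonicity we may assume that $N\ge2$ is an integer. Let $\beta=1/\cE_k(\nu)\ge4$, $\omega_\beta(x)=e^{-\beta(1-\cos x)}$, and $g_N(y)=\langle\omega_{N\beta}(kt+y)\rangle_{N\nu}\le1$. We first show that
\begin{equation}\label{eq:g1}
g_1(y)/g_1(0)\le(1+c\beta y^2)^{-1}\qquad(|y|\le\pi).
\end{equation}
Jensen's inequality gives $g_1(0)\ge1/e$. Splitting according to whether $|kt|_\T\ge|y|/2$ and using Markov's inequality gives $g_1(y)\le C/(\beta y^2)$. Next,
\[
g_1(0)-g_1(y)=\sum_{j\in\Z}e^{-\beta}I_j(\beta)\,\langle\cos jkt\rangle_\nu\,(1-\cos jy),
\]
and every term is nonnegative. For $1\le j\le\sqrt\beta/2$, the inequality $1-\cos jx\le j^2(1-\cos x)$ and \eqref{eq:bessel} give
\[
\langle\cos jkt\rangle_\nu\ge\frac34,\qquad\frac{I_j(\beta)}{I_0(\beta)}\ge1-j^2\Big(1-\frac{I_1(\beta)}{I_0(\beta)}\Big)\ge\frac12 .
\]
Summing over these $j$ yields $g_1(0)-g_1(y)\ge c(1\wedge\beta y^2)$. Together these bounds prove \eqref{eq:g1}.

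Lemma~\ref{lem:ginibre}(ii), with the frequency $k$ repeated, gives $g_N(y)/g_N(0)\le(g_1(y)/g_1(0))^N$. Moreover $\int g_N=\int\omega_{N\beta}\ge c(N\beta)^{-1/2}$, and $\int g_N(y)\cos y\,dy\le\langle\cos kt\rangle_{N\nu}\int g_N$. Therefore
\[
\cE_k(N\nu)\le\frac{\int g_N(y)(1-\cos y)\,dy}{\int g_N(y)\,dy}\le C\sqrt{N\beta}\int_\R\frac{y^2\,dy}{(1+cN\beta y^2/2)^2}\le\frac C{N\beta}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:transfer}}

Let $Q=q/h$, so that $d_q=h/\log Q\ge1$. Let $\lambda=q/(C_1d_q)=Q\log Q/C_1$, where $C_1$ is a large constant. We choose $C_0$ after $C_1$, so that $Q$ is as large as we need and $Q\le\lambda\le Q^{9/8}$. In Steps 1--3, the constants $C$ do not depend on $C_1$. By \eqref{eq:Z}, for every $\mu\in[0,\infty)^s$,
\begin{equation}\label{eq:budget}
\int_x^yD(u\mu)\,\frac{du}u=F(y\mu)-F(x\mu)\le Ch\qquad\text{if }1\le y/x\le Q^2 .
\end{equation}

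\paragraph{Step 1: Reweighting.}
Apply Lemma~\ref{lem:core} to $Q^{1/2}\nu$, and write $\nu'=\nu\one_S$ and $\nu''=\nu\one_{S^c}$. Then $|\nu''|\le ChQ^{-1/2}$. By \eqref{eq:budget}, some $u\in[Q^{1/2},Q^{3/4}]$ has $D(u\nu')\le Cd_q$. Lemma~\ref{lem:decay} applies to $u\nu'$ for each $k\in S$, so
\begin{equation}\label{eq:Dprime}
D(x\nu')\le Cd_q\qquad\text{for all }x\ge Q^{3/4}.
\end{equation}
By \eqref{eq:budget} again, some $M\in[2\lambda,2\lambda Q^{1/8}]$ has $D(M\nu''/2)\le Cd_q$.

Put $Z_x=Z(x\nu'+M\nu'')$. We claim that
\begin{equation}\label{eq:doubling}
\log\frac{Z_x}{Z_\lambda}\le\int_x^\lambda D(u\nu')\,\frac{du}u\le Cd_q\log\frac\lambda x\qquad(1/2\le x\le\lambda).
\end{equation}
The first inequality is the monotonicity of $\cE_k$. The second follows from \eqref{eq:Dprime} if $x\ge Q^{3/4}$. Otherwise it follows from \eqref{eq:budget}, since then $h\le4d_q\log(\lambda/x)$.

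\paragraph{Step 2: Smallness on a segment.}
Let $x\in[1/2,1]$. Since $\Delta$ is nondecreasing, $\Phi(x\nu'+\nu'')\le e^{-q}Z(x\nu')$. Apply Lemma~\ref{lem:amplify} with $K=q/(4\log Q)$. We have $M^K\le e^{q/2}$ and
\[
eM|\nu''|/K\le CQ^{-1/4}\log Q\le Q^{-1/5}.
\]
Hence $\Phi(x\nu'+M\nu'')\le3e^{-q/20}Z(x\nu')$. By \eqref{eq:Z},
\[
Z(x\nu')/Z_\lambda\le Cs\,(2\lambda+M|\nu''|)^{1/2}\le e^{Ch}=e^{Cq/Q}.
\]
So the entire function $\varphi(z)=\Phi(z\nu'+M\nu'')/(2Z_\lambda)$ satisfies $|\varphi|\le e^{-q/30}$ on $[1/2,1]$.

\paragraph{Step 3: Propagation.}
On the disc $|z-\lambda|\le\lambda-1/2$ we have $|\varphi(z)|\le Z_{\operatorname{Re}z}/Z_\lambda$. Let $U\ge0$ be the harmonic function on this disc with boundary values $Cd_q\log^+(\lambda/\operatorname{Re}z)$, with $C$ as in \eqref{eq:doubling}. At the boundary point of angle $\vartheta$ we have $\operatorname{Re}z\ge\lambda(1+\cos\vartheta)/2$, so $U(\lambda)\le Cd_q$.

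The subharmonic function $\log|\varphi|-U$ is at most $0$ on the circle and at most $-q/30$ on the radial slit $[1/2,1]$. In the unit disc, the slit $[-1,-r]$ has harmonic measure $\frac2\pi\arcsin\frac{1-r}{1+r}$ at the origin \cite[Chapter III]{GM}. Our slit therefore has harmonic measure at least $1/(2\pi\lambda)$ at $\lambda$. By the maximum principle,
\[
\log|\varphi(\lambda)|\le Cd_q-\frac q{60\pi\lambda}=\Big(C-\frac{C_1}{60\pi}\Big)d_q\le-\log4
\]
for $C_1$ large. With $\nu^*=\lambda\nu'+M\nu''$, this says that $Z(\nu^*,\alpha)\ge Z(\nu^*)/2$.

\paragraph{Step 4: Conclusion.}
Since $\nu^*\ge\lambda\nu$,
\[
\tfrac12Z(\nu^*)\le Z(\nu^*,\alpha)\le e^{-\frac\lambda2\min_tX_{\nu,\alpha}(t)}\,Z(\nu^*/2).
\]
On the other hand, by Step 1,
\[
F(\nu^*)-F(\nu^*/2)\le D(\nu^*/2)\le D(\lambda\nu'/2)+D(M\nu''/2)\le Cd_q .
\]
Thus $\min_tX_{\nu,\alpha}(t)\le Cd_q/\lambda=CC_1d_q^2/q$. \qed

\section{Minimax upper bounds}\label{sec:upper}

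\emph{In the rest of the paper we divide all lengths by $\sigma$.} The noise is then standard, the signals lie in the ball of radius $\Gamma=1/\sigma$, and
\[
\eta=\sqrt s\,n^{-\frac1{4s-2}},\qquad\tau\le\kappa\le1\wedge\frac\Gamma2,\qquad m=\frac\ell{\log(e+\gamma)}\quad\text{with }\gamma=\frac\ell{\Gamma^2}.
\]
The rate becomes $\min\{\Gamma,\sqrt{s/n}+(\Gamma\wedge\sqrt\ell)d/m\}$ for $m\le s$, and $(\Gamma\wedge\eta)/s$ for $m>s$. We use three estimators, for small, intermediate and large samples.

\subsection{Least squares}

\begin{proposition}\label{prop:ls}
For all $n$, $R_n\le C(\sqrt{s/n}+\sqrt{\log s})$.
\end{proposition}

\begin{proof}
Let $(\tilde\theta,t_1,\dots,t_n)$ minimize $\sum_i\|Y_i-G_{t_i}\tilde\theta\|^2$. By equivariance we may assume that $Y_i=\theta+\xi_i$ and that $\rho:=\rho(\tilde\theta,\theta)=\|\tilde\theta-\theta\|$. Put $v_i=G_{t_i}\tilde\theta-\theta$ and $x_i=G_{t_i}\theta-\theta$. Then $\|v_i\|\ge\rho$ and $\|x_i\|\le2\|v_i\|$. Comparing with the true parameters gives
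\[
\sum_i\|v_i\|^2\le2\sum_i\langle\xi_i,v_i\rangle\le2\sum_i\langle\xi_i,x_i\rangle+2\rho V,\qquad V=\sup_{u\in\T^n}\Big\|\sum_iG_{u_i}\xi_i\Big\| .
\]
By Lemma~\ref{lem:sup}, $\langle\xi_i,x_i\rangle\le\|x_i\|^2/16+16U_i$, where $U_i\ge0$ and $\E U_i\le C\log s$. Hence $n\rho^2\le64\sum_iU_i+4\rho V$.

Rounding each $u_i$ to a grid of mesh $s^{-2}$ changes $V$ by at most $\sum_i\|\xi_i\|/s$. Gaussian concentration and a union bound over the grid then give $\E V\le C(\sqrt{ns}+n\sqrt{\log s})$. The claim follows.
\end{proof}

\subsection{Minimum distance estimation}

\begin{proposition}\label{prop:mid}
There is a universal constant $C_2$ such that $R_n\le C(\Gamma\wedge\sqrt\ell)\,d/m$ whenever $C_2\log s\le m\le s$.
\end{proposition}

\begin{proof}
Take $C_2$ large. Since $\ell\ge m$, we have $s\le e^{\ell/C_2}$ and $n\ge e^{\ell/2}$. Since $\log(e+\gamma)=\ell/m$, we also have $\Gamma^{-2}\le e^{2\ell/C_2}$. As $d\ge c$, it follows that
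\begin{equation}\label{eq:negligible}
\sqrt s\,n^{-1/16}\le C(\Gamma\wedge\sqrt\ell)\,d/m .
\end{equation}

Take a $1/n$-net of the ball of radius $n$ around $Y_1$, with at most $e^{Cs\log n}$ points. Using $Y_2,\dots,Y_n$, select a point $\tilde\theta$ of the net by Yatracos' minimum distance rule \cite[Chapter 6]{DL}. Then $\TV(P_{\tilde\theta},P_\theta)$ is at most three times the best distance over the net, plus twice the largest deviation of the empirical measure over the sets $\{dP_\phi>dP_{\phi'}\}$ with $\phi,\phi'$ in the net. Since $\TV(P_\phi,P_\theta)\le\rho(\phi,\theta)$, Hoeffding's inequality shows that
\[
\TV(P_{\tilde\theta},P_\theta)\le n^{-1/4}
\]
outside an event of probability $Ce^{-c\sqrt n}$. The loss never exceeds $n+\|\xi_1\|$, so this event contributes at most $C/n$ to the risk. We now work on its complement.

If a statistic has variance at most one under two laws at distance $\TV\le1/2$, then by Cauchy--Schwarz its two means differ by at most $\sqrt{8\TV}$. Apply this to the modulus of the $k$th coordinate. Lemma~\ref{lem:invariants}(i) below gives $\big||\tilde\theta_k|-r_k\big|\le Cn^{-1/16}$, where $r_k=|\theta_k|$.

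Let $\phi$, with $\phi_k=e^{i\alpha_k}\theta_k$, have the moduli of $\theta$ and the phases of $\tilde\theta$. Both $\|\phi-\tilde\theta\|$ and $\TV(P_\phi,P_\theta)$ are at most $C\sqrt s\,n^{-1/16}$. By Proposition~\ref{prop:tv},
\[
\Delta(r^2/20)\le e^{-c_1\ell},
\]
where $c_1\in(0,1]$ does not depend on $C_2$ once $C_2$ is large.

Let $K=c_1m/2$ and $M=1\vee(K/\Gamma^2)$. We claim that $\Delta(Mr^2/20)\le e^{-K/2}$. This is clear if $M=1$. Otherwise $M\le\gamma$, so $M^K\le e^{c_1\ell/2}$, and also $M|r^2/20|\le K/20$. Lemma~\ref{lem:amplify} with $\nu=0$ gives $\Phi(Mr^2/20)\le3e^{-K}$, and the claim follows from \eqref{eq:Z}.

Apply Theorem~\ref{thm:transfer} with $q=K/2$. For $C_2$ large we have $q\ge C_0\log s$ and $d_q\le Cd$. Therefore
\[
\rho^2(\phi,\theta)\le\frac{Cd^2}{Mm}\le C(\Gamma^2\wedge m)\frac{d^2}{m^2}.
\]
Together with $m\le\ell$ and \eqref{eq:negligible}, this proves the proposition.
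\end{proof}

\subsection{Lipschitz invariants}

Let $\cB$ be the set of nonzero $b\in\Lambda$ with $\|b\|_1\le2s-1$. It has at most $C^s$ elements. For $b\in\cB$ define
\[
T_b(y)=\min_{k:\,b_k\ne0}|y_k|\cdot\prod_{k:\,b_k\ne0}\big(y_k/|y_k|\big)^{b_k},
\]
extended by continuity. This function is shift invariant and $2s$-Lipschitz. Invariant monomials were renormalized to obtain Lipschitz maps in \cite{CCC}. Let $\mathcal F$ consist of the $T_b$ and of the functions $y\mapsto|y_k|$. Write $w(x,j)=(1\wedge x/j)^j$, with $w(x,0)=1$.

\begin{lemma}\label{lem:invariants}
Let $r_k=|\theta_k|$, $r_k'=|\phi_k|$ and $\alpha_k=\arg\phi_k-\arg\theta_k$, where the argument of $0$ is arbitrary.
\begin{itemize}
\item[(i)] If the means of $|y_k|$ under $P_\theta$ and $P_\phi$ differ by at most $\delta$, then $|r_k-r_k'|\,\big(1\wedge(r_k\vee r_k')\big)\le C\delta$.
\item[(ii)] If the means of $T_b$ differ by at most $\delta$, and $k_0$ minimizes $r_k$ over the support of $b$, then
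\[
(1\vee r_{k_0}^2)\prod_kw(r_k^2,|b_k|)\;|b\cdot\alpha|_\T^2\le C^s\delta^2 .
\]
\end{itemize}
\end{lemma}

\begin{proof}
By invariance we may take the observation to be $y=\theta+\xi$. Given the moduli, the phases $\arg y_k-\arg\theta_k$ are independent and symmetric, with $j$th Fourier coefficient $(I_j/I_0)(r_k|y_k|)$. For $j\ge1$, the event $|y_k|\ge r_k+\sqrt j$ has probability at least $c^j$. On this event the coefficient is at least $3^{-j}w(r_k^2,j)^{1/2}$, by \eqref{eq:bessel}.

The derivative of $\E|y_k|$ with respect to $r_k$ is $\E\cos(\arg y_k-\arg\theta_k)\ge c(1\wedge r_k)$. This proves (i).

Similarly, $\E_\theta T_b$ equals $e^{ib\cdot\arg\theta}$ times a real number that is at least $c^s(1+r_{k_0})\prod_kw(r_k^2,|b_k|)^{1/2}$. Also, $\E_\phi T_b$ is a nonnegative multiple of $e^{ib\cdot\arg\phi}$. Part (ii) follows from the inequality $|ue^{ix}-u'e^{ix'}|\ge\frac u2|e^{ix}-e^{ix'}|$ for $u,u'\ge0$.
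\end{proof}

\begin{proposition}\label{prop:stability}
Let $\theta,\phi\in\Theta(\kappa,\tau)$ satisfy $|\E_\theta T-\E_\phi T|\le\delta$ for all $T\in\mathcal F$. Then
\[
\rho(\phi,\theta)\le\frac Cs\,\zeta\big(C\sqrt s\,\delta^{\frac1{2s-1}}\big)+C^s\Big(\delta+\sqrt\delta\wedge\frac\delta\tau\Big).
\]
\end{proposition}

\begin{proof}
We may assume $\delta>0$, and we keep the notation of Lemma~\ref{lem:invariants}. By part (i), $\|r-r'\|$ is bounded by the last term. So we may assume $\theta\ne0$, and it remains to bound $\min_tX_{r^2,\alpha}(t)$. For a large constant $C_3$, set
\[
z=\zeta\big(C_3\sqrt s\,\delta^{\frac1{2s-1}}\big)\vee C_3^{2s-1}\sqrt s\,\delta,\qquad\bar\tau=(z\vee\tau)\wedge\sqrt s,\qquad\bar\kappa=(z\vee\kappa)\wedge\sqrt s .
\]
Considering $z\le\sqrt s$ and $z>\sqrt s$ separately gives
\begin{equation}\label{eq:zchoice}
z\,(\bar\tau\bar\kappa)^{s-1}\ge(C_3\sqrt s)^{2s-1}\delta .
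\end{equation}
Let $M=s/z^2$ and $\nu=Mr^2$. We will show that $\Delta(\nu)\le e^{-C_0s}$. Theorem~\ref{thm:transfer} with $q=C_0s$, for which $d_q\le C$, then gives $\min_tX_{r^2,\alpha}(t)\le Cz^2/s^2$. This proves the proposition.

Let $p$ maximize $r_k$, and let $A$ be as in \eqref{eq:poisson}. We choose a set $I\subset[s]$ with two properties. First,
\begin{equation}\label{eq:conditioning}
\p\big[A\in\Lambda\mid(A_k)_{k\in I}\big]\le Cs^2Z(\nu).
\end{equation}
Second, whenever $A\in\Lambda$ we can write $A=\sum_bN_bb$ with integers $N_b\ge0$ such that $N_b|b_k|\le|A_k|$ for $k\in I$. Here $b$ ranges over elements of $\cB$ supported on $\{k:r_k>0\}$.

\emph{Case a: $r_p\le z$.} Take $I=[s]$. Then $|\nu|\le s^2$, and \eqref{eq:Z} gives \eqref{eq:conditioning}. The decomposition is Lemma~\ref{lem:zerosum}. In this case $\tau\le\kappa\le z$, so $\bar\tau=\bar\kappa$.

\emph{Case b: $r_p>z$.} Take $I=[s]\setminus\{p\}$. The left side of \eqref{eq:conditioning} is at most $\max_j\p[A_p=j]\le C(1+\nu_p)^{-1/2}$. Since $|\nu|\le s\nu_p$, \eqref{eq:Z} again gives \eqref{eq:conditioning}.

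For the decomposition, list $|A_k|$ copies of $k\operatorname{sgn}A_k$ for each $k\in I$. The sum of the list is divisible by $p$. Any $p$ integers contain a nonempty subfamily with sum divisible by $p$, so the list splits into blocks of length at most $p$ with this property. Complete each block to a relation $b$ by choosing $b_p$. Then $\sum_{k\in I}|b_k|\le p\le s$ and $|b_p|\le\max I$, so $\|b\|_1\le2s-1$. We use only relations of this form.

In both cases, a nonzero relation involves at least two frequencies. We may therefore take the index $k_0=k_0(b)$ of Lemma~\ref{lem:invariants} in $I$. Then
\[
N_b\le|A_{k_0}|\prod_{k\in I}\one_{|A_k|\ge|b_k|},\qquad1-\cos(A\cdot\alpha)\le|\cB|\sum_bN_b^2\,|b\cdot\alpha|_\T^2 .
\]
We have $\E A_k^2=\nu_k$, and $|A_k|$ is dominated by a $\mathrm{Poi}(\nu_k)$ variable. Hence, for $j\ge1$,
\[
\p[|A_k|\ge j]\le e^jw(\nu_k,j),\qquad\E\big[A_k^2\one_{|A_k|\ge j}\big]\le C^j(1\vee\nu_k)\,w(\nu_k,j).
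\]
Combining these bounds with \eqref{eq:poisson}, \eqref{eq:conditioning} and Lemma~\ref{lem:invariants}(ii) yields
\begin{equation}\label{eq:ratio}
\Delta(\nu)\le C^s\delta^2\max_b\frac{(1\vee Mr_{k_0}^2)\prod_{k\in I}w(Mr_k^2,|b_k|)}{(1\vee r_{k_0}^2)\prod_{k\in[s]}w(r_k^2,|b_k|)} .
\end{equation}

Regard $w(x,j)$ as a product of $j$ equal factors, with $j=|b_k|\le2s$. Since $r_k\ge\tau$, each factor with $k\in I$ contributes at most
\[
\frac{1\wedge Mr_k^2/j}{1\wedge r_k^2/j}\le(1\vee M)\wedge(1\vee j/r_k^2)\le\frac{2s}{\bar\tau^2}.
\]
One factor with $k=k_0$ is combined with the prefactor instead. Since $x/j\le(1\vee x)(1\wedge x/j)\le x$, the two together contribute at most $2sM$. In Case b, each factor with $k=p$ contributes at most $2s/\bar\kappa^2$, because $r_p\ge z\vee\kappa$.

There are at most $2s-2$ factors besides the special one. In Case b, at most $s-1$ of them have $k\in I$. Since $1\le s/\bar\kappa^2\le s/\bar\tau^2$, we obtain in both cases
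\[
\Delta(\nu)\le C^s\delta^2\,\frac s{z^2}\Big(\frac s{\bar\tau^2}\Big)^{s-1}\Big(\frac s{\bar\kappa^2}\Big)^{s-1}\le C^s\,C_3^{-(4s-2)},
\]
by \eqref{eq:zchoice}. This is at most $e^{-C_0s}$ for $C_3$ large.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:upper} and of the upper bound in Theorem~\ref{thm:classes}}

Suppose first that $m\le s$. If $m\ge C_2\log s$, apply Proposition~\ref{prop:mid}. Otherwise $d/m\ge c$, and we apply Proposition~\ref{prop:ls}. The zero estimator gives $R_n\le\Gamma$. This proves Theorem~\ref{thm:upper} for $m\le s$. Its remaining case is Theorem~\ref{thm:classes} with $\kappa=\tau=0$.

Now let $m\ge s$. As a function of $n$, the quantity $m$ increases by steps of less than one, starting from a value below $s$. So some $n'\le n$ has parameters $\ell',m',d'$ with $s-1\le m'\le s$ and $d'\asymp1$. Moreover,
\[
n's=(e+\ell'/\Gamma^2)^{m'}\ge e^{s-2}(e+\ell'/\Gamma^2),
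\]
so $\sqrt{s/n'}\le C(\Gamma\wedge1)/s$. The case already proved gives
\begin{equation}\label{eq:plateau}
R_n(\kappa,\tau)\le R_{n'}\le C(\Gamma\wedge\sqrt\ell)/s .
\end{equation}
It remains to show that $R_n(\kappa,\tau)\le C\zeta(C\eta)/s$. Let $C_4$ be a large constant. If $n\le C_4^s$, then $1\vee\sqrt\ell\le C\eta$. Since $\kappa\le1$, we have $\zeta(C\eta)=C\eta$, and \eqref{eq:plateau} suffices.

If $n>C_4^s$, let $\bar T$ denote the empirical mean of $T$. Let $\tilde\theta$ minimize $\max_{T\in\mathcal F}|\bar T-\E_\phi T|$ over $\phi$ in the compact set $\Theta(\kappa,\tau)$. Proposition~\ref{prop:stability} applies with $\delta=2\max_T|\bar T-\E_\theta T|$. The statistics are invariant and Lipschitz, so the Gaussian Poincar\'e inequality gives $\E\delta\le C^s/\sqrt n$. The bound in Proposition~\ref{prop:stability} is increasing and concave in $\delta$, so
\[
\E\rho(\tilde\theta,\theta)\le\frac Cs\zeta(C\eta)+C^s\Big(n^{-1/4}\wedge\frac1{\tau\sqrt n}\Big).
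\]
Since $\tau\le\kappa\le1$, for every $C'\ge1$ we have
\[
\zeta(C'\eta)\ge n^{-\frac1{2s}}\wedge\frac{C'^{\,2s-1}}{\tau\sqrt n}.
\]
Finally, $sC^sn^{-1/4}\le Cn^{-1/(2s)}$: this is trivial for $s=2$, and it holds for $s\ge3$ when $C_4$ is large. So the second term in the risk is absorbed by the first, after enlarging the constants. \qed

\section{Minimax lower bounds}\label{sec:lower}

We use Le Cam's two-point method \cite{Tsy}. If $\theta$ and $\phi$ belong to the class and $n\chi^2(P_\theta\,\|\,P_\phi)\le1/2$, then the minimax risk is at least $c\rho(\phi,\theta)$. The divergence is controlled by Lemma~\ref{lem:chi}.

\subsection{Two frequencies}

The following construction uses the pair of consecutive frequencies from \cite{BRW}, with the amplitudes optimized. Let $\eta_p$ and $\zeta_p$ denote $\eta$ and $\zeta$ with $p$ in place of $s$.

\begin{proposition}\label{prop:two}
For $2\le p\le s$ and all $n$, $R_n(\kappa,\tau)\ge\frac cp\big(\Gamma\wedge\zeta_p(c\eta_p)\big)$.
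\end{proposition}

\begin{proof}
For a small constant $c_2$, let
\[
z=\zeta_p(c_2\eta_p)\wedge\frac\Gamma2,\qquad a=z\vee\kappa,\qquad b=z\vee\tau,\qquad u=z/b .
\]
Then $b^2\le a^2\le p/2$. Let $\theta_p=a$ and $\theta_{p-1}=b$, with all other coordinates zero. Let $\phi$ be obtained with $\alpha_p=0$ and $\alpha_{p-1}=u/p$. Both signals lie in the class.

For any $t$, the angles $\beta=(p-1)t+u/p$ and $\beta'=pt$ satisfy $p\beta-(p-1)\beta'=u$. One of them is therefore at distance at least $u/(2p)$ from $2\pi\Z$. Hence $\rho(\phi,\theta)\ge cbu/p=cz/p$.

The relations on this support are $(A_{p-1},A_p)=j(p,1-p)$ with $j\in\Z$, and for these $A\cdot\alpha=ju$. Use \eqref{eq:poisson}, the bound $\p[A_k=l]\le(\nu_k/2)^{|l|}/|l|!$, and $(jl)!\ge j!\,(l!)^j$. This gives
\[
\Phi(r^2)\le u^2\sum_{j\ge1}\frac{j^2v^j}{j!}\le Cu^2v,\qquad\text{where }v=\frac{(b^2/2)^p(a^2/2)^{p-1}}{p!\,(p-1)!}\le1 .
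\]
By Lemma~\ref{lem:chi} and the definition of $\zeta_p$,
\[
n\chi^2(P_\theta\,\|\,P_\phi)\le n\,(C/p)^{2p-1}\big(z\,b^{p-1}a^{p-1}\big)^2\le(Cc_2^2)^{2p-1}\le1/2.\qedhere
\]
\end{proof}

\subsection{Many frequencies}

\begin{lemma}\label{lem:many}
Let $j\ge1$ be an integer, let $q\ge j\vee2$, and suppose that $P=(4eq/j)^j\le s/2$. For every $v>0$ there are $\theta$ and $\phi$ with equal moduli and squared norm $v$, such that their support carries no nonzero relation of length at most $q$, and $\rho(\phi,\theta)\ge c\sqrt v\,j/q$.
\end{lemma}

\begin{proof}
Choose a prime $p\in(P,2P]$, and note that $q<p\le s$. Draw $k_1,\dots,k_j$ independently and uniformly from $[p]$. There are at most $P$ vectors $a\in\Z^j$ with $\|a\|_1\le q$. Each nonzero one satisfies $\sum_ia_ik_i\equiv0\pmod p$ with probability $1/p$. So for some choice of the $k_i$, none does. The frequencies $k_1,\dots,k_j,p$ are then distinct and have no nonzero relation of length at most $q$.

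Let $\theta$ have equal moduli on these frequencies, and let $\phi$ have the same moduli and independent uniform phases. For fixed $t$, a volume bound gives
\[
\p\big[\|G_t\theta-\phi\|\le2\eps\sqrt v\big]\le(C\eps)^{j+1}.
\]
The map $t\mapsto G_t\theta$ is $p\sqrt v$-Lipschitz. A union bound over $7p/\eps$ values of $t$ gives $\p[\rho(\phi,\theta)\le\eps\sqrt v]\le7Cp\,(C\eps)^j$. This is less than one for $\eps=cp^{-1/j}\asymp j/q$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower} and of the lower bound in Theorem~\ref{thm:classes}}

Proposition~\ref{prop:two} with $p=s$ gives the lower bound in Theorem~\ref{thm:classes}, and hence Theorem~\ref{thm:lower} for $m>s$. Now let $m\le s$. We prove that
\begin{equation}\label{eq:twolower}
R_n\ge c\big(\Gamma\wedge\sqrt{s/n}\big)\qquad\text{and}\qquad R_n\ge c\,(\Gamma\wedge\sqrt\ell)\,(1\wedge d/m).
\end{equation}
These bounds imply the theorem, because $\Gamma^2\ge\ell$ forces $m\ge\ell/2\ge d/2$.

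For the first bound, reveal the shifts and draw $\theta$ uniformly from the ball of radius $\eps=\Gamma\wedge\sqrt{s/n}$. The mutual information between $\theta$ and the data is at most $n\eps^2/2\le s/2$. An orbit that meets the ball of radius $2\eps$ is covered by $Cs/c$ balls of radius $c\eps$. Its $c\eps$-neighborhood therefore has prior mass at most $(Cs/c)(2c)^{2s}\le e^{-4s}$ for small $c$. By Fano's inequality, any estimator has loss at most $c\eps$ with probability at most $(s/2+\log2)/(4s)\le1/2$.

For the second bound, let $v=\Gamma^2\wedge\ell$ and $q=C_5m$. For $C_5$ large, the definition of $m$ gives $q/v\ge e^{5/2}(e+\gamma)^{1/2}$. Let $j=\lfloor c_3(d\wedge m)\rfloor$, where the small constant $c_3$ is chosen after $C_5$.

Suppose that $j\ge1$. The function $x\mapsto x\log(4eq/x)$ is increasing on $(0,q]$, and $m/d\le(e+m/\log s)^2$. Hence $j\log(4eq/j)\le\frac14\log s$ for $c_3$ small, and Lemma~\ref{lem:many} applies. For the resulting pair, \eqref{eq:poisson} gives $\Phi(r^2)\le2\,\p[\mathrm{Poi}(v)>q]$. By Lemma~\ref{lem:chi},
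\[
\chi^2(P_\theta\,\|\,P_\phi)\le4\,(e^{5/2}v/q)^q\le4e^{-C_5\ell/2}\le\frac1{2n}.
\]
Thus $R_n\ge c\sqrt v\,j/q$, as required.

Suppose that $j=0$. Then $1\wedge d/m\le C/p$ for $p=2\vee\lceil m\rceil\le s$. For every $p\ge2\vee m$ we have $n^{1/(4p-2)}\le e^{\ell/(3m)}=(e+\gamma)^{1/3}$, and so
\begin{equation}\label{eq:eta}
\eta_p\ge\frac{\sqrt\ell}{(e+\gamma)^{1/3}\sqrt{\log(e+\gamma)}}\ge c\,(\Gamma\wedge\sqrt\ell).
\end{equation}
Proposition~\ref{prop:two} with $\kappa=\tau=0$ completes the proof of \eqref{eq:twolower}. \qed

\appendix

\section{Information geometry of phase twists}\label{app:info}

Throughout this section, $r_k=|\theta_k|$ and $\phi_k=e^{i\alpha_k}\theta_k$. We write $f_\theta$ for the density of $P_\theta$ and $\mathsf g$ for the standard Gaussian density. The first lemma is the $\chi^2$ computation of \cite{BRW} in our notation.

\begin{lemma}\label{lem:chi}
$\chi^2(P_\theta\,\|\,P_\phi)\le2e^{3\|\theta\|^2/2}\,\Phi(r^2)$.
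\end{lemma}

\begin{proof}
Since $\int G_t\phi\,dt=0$, Jensen's inequality gives $f_\phi\ge e^{-\|\theta\|^2/2}\,\mathsf g$. Moreover,
\[
\int\frac{(f_\theta-f_\phi)^2}{\mathsf g}=2\int\big(e^{\langle\theta,G_t\theta\rangle}-e^{\langle\theta,G_t\phi\rangle}\big)dt=2e^{\|\theta\|^2}\Phi(r^2).\qedhere
\]
\end{proof}

In the other direction we need a bound that does not deteriorate with $\|\theta\|$. As in work on high-dimensional mixtures \cite{DWYZ}, we use the fact that the moment tensors have low rank.

\begin{proposition}\label{prop:tv}
$\Delta(r^2/20)\le Cs^C\,\TV(P_\theta,P_\phi)^c$.
\end{proposition}

\begin{proof}
Write $\eps=\TV(P_\theta,P_\phi)$ and $Z=Z(r^2/20)$. Let $\mu$ and $\mu'$ be the laws of $G_t\theta-\theta$ and $G_t\phi-\theta$, and put $\mu_\pm=\mu\pm\mu'$. Then
\[
\Phi(r^2/20)=\int e^{-\|x\|^2/40}d\mu_-,\qquad\int e^{-\lambda\|x\|^2/2}d\mu_+\le2Z(\lambda r^2)\quad(\lambda>0).
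\]
Let $\xi_1,\xi_2\sim\mathcal N(0,I/2)$ be independent, and let $L_i(x)=\exp(\langle\xi_i,x\rangle-\|x\|^2/4)$. Then $\E L_i(x)=1$ and $\|L_i(x)\|_q=e^{(q-1)\|x\|^2/4}$. Put $B_\pm=\int L_1L_2\,d\mu_\pm$. We have
\[
H:=\frac{|B_-|}{B_+}=\frac{|f_\theta-f_\phi|}{f_\theta+f_\phi}(\theta+\xi_1+\xi_2)\le1 .
\]
This ratio of densities is shift invariant, so $\E H\le2\eps$.

Let $W$ be the supremum of $\exp(\langle\xi_1,x\rangle-\|x\|^2/16)$ over the support of $\mu_+$. Lemma~\ref{lem:sup}, applied to the two rescaled curves, gives $\p[W>w]\le Cs^3w^{-1/32}$.

Condition on $\xi_1$, so that norms and $\E_2$ refer to $\xi_2$. Minkowski's inequality gives $\|B_+\|_{3/2}\le W\int e^{-\|x\|^2/16}d\mu_+\le2WZ$. H\"older's inequality then gives
\[
\|B_-\|_{6/5}\le2WZ\,(\E_2H)^{1/6}.
\]
Let $\mathsf M_j=\int x^{\otimes j}L_1\,d\mu_-$. The projection of $B_-$ on the $j$th Wiener chaos has squared norm $\|\mathsf M_j\|_{\mathrm{HS}}^2/(2^jj!)$. By Gaussian hypercontractivity \cite[Chapter 11]{OD}, its norm is at most $5^{j/2}\|B_-\|_{6/5}$. Hence $\|\mathsf M_j\|_{\mathrm{HS}}\le10^{j/2}\sqrt{j!}\,\|B_-\|_{6/5}$.

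View $\mathsf M_{2j}$ as a matrix acting on $(\R^{2s})^{\otimes j}$. Along each of the two curves, $x^{\otimes j}$ is a trigonometric polynomial of degree at most $js$. So this matrix has rank at most $4js+2$, and
\[
\Big|\int\|x\|^{2j}L_1\,d\mu_-\Big|=|\operatorname{tr}\mathsf M_{2j}|\le\sqrt{4js+2}\;20^j\,j!\,\|B_-\|_{6/5}.
\]
Summing the exponential series yields
\[
\Big|\int e^{-\|x\|^2/40}L_1\,d\mu_-\Big|\le C\sqrt s\,WZ\,(\E_2H)^{1/6}.
\]

The integral on the left has expectation $\Phi(r^2/20)$. The event $W\le w$ contributes at most $C\sqrt s\,wZ\eps^{1/6}$. By H\"older's inequality with $q=21/20$ and \eqref{eq:Z}, the event $W>w$ contributes at most
\[
\p[W>w]^{1/21}\int e^{-\|x\|^2/80}d\mu_+\le CsZ\,\p[W>w]^{1/21}.
\]
Taking $w=\eps^{-1/12}$ completes the proof.
\end{proof}

\section{Additional lemmas}\label{app:lemmas}

\begin{lemma}\label{lem:sup}
Let $x:\T\to\R^{2s}$ be a trigonometric polynomial of degree at most $s$, and let $\xi\sim\mathcal N(0,I_{2s})$. Then $U=\sup_t\big(\langle\xi,x(t)\rangle-\|x(t)\|^2\big)$ satisfies $\E e^{U/4}\le Cs^3$.
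\end{lemma}

\begin{proof}
Fix an integer $N\ge1$. Each hyperplane $\{x_i=j/s\}$ with $|j|\le Ns$ either contains the curve or meets it at no more than $2s$ times. These times cut $\T$ into at most $Cs^3N$ arcs. An arc whose image meets the open ball of radius $N$ stays in a cube of side $1/s$. So the part of the curve with $N-1\le\|x\|<N$ has a $\sqrt{2/s}$-net of at most $Cs^3N$ of its points.

Let $x_0$ range over the union of these nets. Then
\[
U\le1+\sqrt{2/s}\,\|\xi\|+\max_{x_0}\big(\langle\xi,x_0\rangle-\|x_0\|^2/2\big).
\]
Since $\E e^{\|\xi\|/\sqrt{2s}}\le C$, the Cauchy--Schwarz inequality gives $(\E e^{U/4})^2\le C\sum_{x_0}e^{-\|x_0\|^2/8}\le Cs^3$.
\end{proof}

The last lemma is due to Lambert \cite{Lam}.

\begin{lemma}\label{lem:zerosum}
Every $a\in\Lambda$ is a sum of elements $b\in\cB$ whose nonzero coordinates have the same signs as those of $a$.
\end{lemma}

\begin{proof}
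List $|a_k|$ copies of $k\operatorname{sgn}a_k$ for each $k$, and split this list into minimal blocks of sum zero. By symmetry we may assume that $+s$ does not occur. Order a block by adding a negative term when the current sum is positive, and a positive term otherwise. All partial sums then lie in $[-s+1,s-1]$. By minimality they are distinct, so the block has at most $2s-1$ terms.
\end{proof}

\end{document}
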